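\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Op}{Op}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Waves across a curved interface]{Waves across a curved interface:
Strichartz estimates and global solutions of the energy-critical equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the wave equation on $n$ compact Riemannian manifolds, glued along
a common boundary hypersurface by Kirchhoff conditions. For $n=2$ this is a
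medium whose coefficients jump across a smooth interface. If the tangential wave
speeds never all coincide, we show that the problem satisfies exactly the same
$L^p_tL^q_x$ Strichartz estimates, $2<p<\infty$, as the uncoupled Dirichlet
problems on the pieces. No convexity is assumed. The proof rests on a lower
bound for the Wronskian of the star-shaped network that one obtains by freezing
the tangential variables.

Further we prove that $u_{tt}-\dive(c\nabla u)+u^5=0$ is globally well-posed for
all data of finite energy in a bounded domain of $\R^3$, when the piecewise
smooth matrix $c$ has a definite jump across a closed surface.
\end{abstract}

\maketitle

\section{Introduction}

\noindent A wave in a composite medium is split at every interface into a
reflected and a refracted part. If the interface is curved, the wave may also be
guided along it by repeated reflection, and it then forms caustics in
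arbitrarily short time. We ask how strongly these effects can concentrate a
wave, and whether they can produce a singularity in a nonlinear equation.

The model problem is the following. A smooth bounded domain $\Omega\subset\R^3$
is divided into two parts by a smooth closed surface $\Sigma$. The symmetric
positive definite matrix $c(x)$ is smooth on either part and jumps across
$\Sigma$. Given real data in $H^1_0(\Omega)\times L^2(\Omega)$, find $u$ with
\begin{equation}\label{nlw}
 u_{tt}-\dive(c\nabla u)+u^5=0\ \text{ in }\R\times\Omega,\qquad
 u|_{\partial\Omega}=0 .
\end{equation}
For $c\equiv1$ this was solved by Burq, Lebeau and Planchon \cite{BLP}. For
discontinuous $c$, to our knowledge, even local well-posedness was open. The
energy method reaches only the cubic power. The quintic power requires
Strichartz estimates
\begin{equation}\label{str}
 \|u\|_{L^p((0,1);L^q)}\le C\bigl(\|u(0)\|_{H^\gamma}+\|u_t(0)\|_{H^{\gamma-1}}\bigr)
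\end{equation}
for the linear equation without loss of derivatives, and we know of no such
estimate, beyond Sobolev's embedding, for a jump across a curved interface.

We settle both questions. The linear one is treated in any dimension and for any
number $n$ of sheets meeting along $\Sigma$. The only hypothesis is that their
tangential wave speeds never all coincide, see $(J)$ in Section~\ref{sec.data}.
\begin{itemize}
\item For $2<p<\infty$, the transmission problem satisfies \eqref{str} if and
only if the Dirichlet problems on all the sheets do (Theorem~\ref{th.equiv}). In
particular it satisfies all these estimates in the range that \cite{BSS} obtains
for general manifolds with boundary (Corollary~\ref{cor.bss}).
\item Equation \eqref{nlw} is globally well-posed for all data of finite energy
if the jump of $c$ is a definite matrix at each point of $\Sigma$
(Theorem~\ref{th.global}). For scalar $c$ this means that the jump does not
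vanish. The size of the jump and the shape of $\Sigma$ are arbitrary.
\end{itemize}

Our starting point is the work of Ali Mehmeti, Haller-Dintelmann and R\'egnier
\cite{AHR} on the operator $(-c_k\partial_x^2+a_k)_k$ on a star-shaped network.
In their spectral representation the branches are coupled through one scalar
function, the Wronskian. Up to a factor $\pm i$ it equals $w=\sum_kc_k\xi_k$,
where $\xi_k^2=(\lambda-a_k)/c_k$. Propagating branches contribute to the real
part of $w$, and branches in the tunnel regime to its imaginary part, each with a
fixed sign. Hence no cancellation occurs, and
$|w|^2\ge\sum_kc_k|\lambda-a_k|$. If one freezes a position and a frequency
tangent to $\Sigma$, our problem becomes such a network, and the tunnel effect
becomes total reflection. Hypothesis $(J)$ says that the branches are never all at
threshold together. Then $w$ does not vanish, even at glancing frequencies.

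In Section~\ref{sec.trace} we deduce from this that solutions of finite energy
have traces in $H^1$ on $\Sigma$. In Section~\ref{sec.comp} we pair these traces
with the normal derivatives of Dirichlet solutions. This gives the equivalence of
the two families of estimates, and no parametrix for gliding rays is needed. In
Section~\ref{sec.apriori} we bound the traces of solutions of \eqref{nlw} in terms
of the energy alone. The two media then decouple near a possible blow-up time. In
Section~\ref{sec.global} we exclude concentration in each medium, using its own
light cone.

We close with the related literature. In dimension one, dispersive and Strichartz
estimates for step and $BV$ coefficients are studied in \cite{Ba,BP1,BIZ}. In
higher dimension, Tataru \cite{Ta} treats Lipschitz and H\"older coefficients,
with loss. Frey and Schippa \cite{FS} allow $BV$ coefficients in operators of the
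separated form $\sum_j\partial_jc_j(x_j)\partial_j$. There the interfaces are flat
and the tangential speeds are continuous. See \cite{FM} for a recent extension to
time-dependent Lipschitz coefficients. For the Dirichlet problem we refer to
\cite{SmSo95,BLP,BSS,ILLP}, and to \cite{Iv} for counterexamples. Global existence
for the quintic equation is known in $\R^3$ \cite{Gr,ShSt}, for smooth variable
coefficients \cite{IM}, and in domains \cite{SmSo95,BLP,BP2}. Quasilinear
transmission problems are solved locally, at high regularity, in \cite{AO}.

Several of our tools are borrowed. The non-vanishing of $w$ is a uniform
Lopatinskii condition, and Theorem~\ref{th.trace} is an estimate of the type of
Kreiss and Sakamoto \cite{Kr,Sa}, for which we give a direct proof. Its Dirichlet
case is the hidden regularity of \cite{LLT}. Combining $L^2_t$ estimates with the
Christ--Kiselev lemma goes back to \cite{SmSo00,Bu,RS}. Rellich identities for
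monotone jumps appear in \cite{Li,EFV}. The non-concentration argument follows
\cite{Gr,ShSt}, and the idea of controlling its boundary terms by an a priori trace
estimate is due to \cite{BLP}.

\section{Geometric data and the operators}\label{sec.data}

\paragraph{\bf The sheets}
Let $d,n\ge2$, and let $\Sigma$ be a compact $(d-1)$-manifold without boundary,
with a smooth positive density $dy$. For $k=1,\dots,n$, let
$(\overline{\Omega_k},\mathrm g_k)$ be a smooth compact Riemannian $d$-manifold,
not necessarily connected, with a smooth positive density $\mu_k$. Its boundary
is the disjoint union of $\Sigma$ and a possibly empty closed manifold
$\Gamma_k$. We glue the sheets along $\Sigma$ and write $L^q$ for
$\prod_kL^q(\Omega_k,\mu_k)$. The norm and scalar product of $H=L^2$ are
$\|\cdot\|$ and $(\cdot,\cdot)$. Those of $L^2(\Sigma,dy)$ carry an index $\Sigma$.

Let $\Delta_k$ be the Laplacian of $\mathrm g_k$ that is symmetric for $\mu_k$. In
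geodesic normal coordinates $(s,y)\in[0,s_0)\times\Sigma$ we have
\[
 \mu_k=m_k(s,y)\,ds\,dy,\qquad
 -\Delta_k=-\partial_s^2+B_k(s)+\text{first order terms}.
\]
Here $B_k(s)$ is a symmetric second order operator in $L^2(\Sigma,dy)$. Its
principal symbol $a_k(s,y,\eta)$ is a positive definite quadratic form in $\eta$.
When $s$ is omitted, we mean $s=0$.

\medskip
\paragraph{\bf Coupling conditions} For $u=(u_1,\dots,u_n)$ these are
\begin{align*}
 (T_0)\quad&u_1=\dots=u_n\text{ on }\Sigma,\qquad u_k=0\text{ on }\Gamma_k,\\
 (T_1)\quad&\textstyle\sum_km_k\,\partial_su_k=0\text{ on }\Sigma.
\end{align*}
Throughout we assume:
\begin{itemize}
\item[$(J)$] For each $(y,\eta)\in T^*\Sigma$ with $\eta\ne0$, the numbers
$a_1(y,\eta),\dots,a_n(y,\eta)$ are not all equal.
\end{itemize}

\medskip
\paragraph{\bf The operators}
Let $A$ be the self-adjoint operator in $H$ defined by the form
$\sum_k\int|\nabla u_k|^2d\mu_k$ on
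$V=\{u\in\prod_kH^1(\Omega_k):(T_0)\}$. Let $A_D$ be defined by the same form on
$\prod_kH^1_0(\Omega_k)$. Both are non-negative and have compact resolvent. By
elliptic regularity,
$D(A)=\{u\in\prod_kH^2(\Omega_k):(T_0),(T_1)\}$, and the eigenfunctions of $A$ and
$A_D$ are smooth on each $\overline{\Omega_k}$.

Both forms are Markovian, and Nash's inequality holds on each sheet. Hence
\cite[Chapters 1, 2]{Da}, for $B\in\{A,A_D\}$, $\lambda\ge1$ and $2\le q<\infty$,
\begin{equation}\label{heat}
 \|e^{-B/\lambda^2}\|_{L^q\to L^q}\le1,\qquad
 \|e^{-B/\lambda^2}\|_{L^2\to L^q}\le C\lambda^{\frac d2-\frac dq}.
\end{equation}

For a non-negative self-adjoint operator $B$ in $H$ with compact resolvent, let
$\cE_B$ be the space of finite sums of eigenfunctions. Put
$\|v\|_{\gamma,B}=\|(1+B)^{\gamma/2}v\|$ and
$\Pi_m=\mathbf 1_{[m,m+1)}(\sqrt B)$ for $m=0,1,\dots$

\begin{defi}
We say that $B$ has the property $S(p,q,\gamma)$ if
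\[
 \|u\|_{L^p((0,1);L^q)}\le C\bigl(\|u(0)\|_{\gamma,B}+\|u_t(0)\|_{\gamma-1,B}\bigr)
\]
for all solutions of $u_{tt}+Bu=0$ with data in $\cE_B$.
\end{defi}

We only consider exponents with
\begin{equation}\label{range}
 2<p<\infty,\qquad 2\le q<\infty,\qquad \gamma\ge\frac d2-\frac dq-\frac1p ,
\end{equation}
the last condition being the one imposed by scaling.

\medskip
\paragraph{\bf Two media}
Let $\Omega\subset\R^d$ be a smooth bounded domain and $\Sigma\subset\Omega$ a
smooth compact hypersurface without boundary. Suppose that $\Omega\setminus\Sigma$
is the disjoint union of open sets $\Omega_1,\Omega_2$ with
$\Sigma\subset\partial\Omega_1\cap\partial\Omega_2$. Let $c=c_k$ on $\Omega_k$,
where $c_k$ is a real symmetric positive definite matrix, smooth on
$\overline{\Omega_k}$. With $\mathrm g_k=c_k^{-1}$ and $\mu_k=dx$ we get
$V=H^1_0(\Omega)$ and $A=-\dive(c\nabla)$. Condition $(T_1)$ says that
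$c\nabla u\cdot\nu$ is continuous across $\Sigma$, where $\nu$ is a unit normal.
Since $a_k(y,\eta)$ is the minimum of $c_k(y)\zeta\cdot\zeta$ over the covectors
$\zeta$ extending $\eta$, hypothesis $(J)$ follows from
\begin{itemize}
\item[$(J')$] At each point of $\Sigma$, the matrix $c_2-c_1$ is positive definite
or negative definite.
\end{itemize}
The operator $-\varrho^{-1}\dive(c\nabla)$ with piecewise smooth positive scalars
$\varrho,c$ fits into the framework too. For it, $(J)$ means that the speed
$\sqrt{c/\varrho}$ jumps at every point of $\Sigma$.

\section{The Wronskian and traces on the interface}\label{sec.trace}

\noindent We normalize the frequency to $1$. On $T^*\Sigma$ put
\[
 \xi_k=\begin{cases}\sqrt{1-a_k},&a_k\le1,\\-i\sqrt{a_k-1},&a_k>1,\end{cases}
 \qquad w=\sum_{k=1}^nm_k\xi_k .
\]
Thus $e^{-i\xi_ks}$ is a propagating or a decaying wave on the $k$-th branch of the
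frozen network. The first inequality below is the one from \cite[Section 3]{AHR}.

\begin{lem}\label{lem.w}
There is $\delta>0$ such that
$|w|^2\ge\sum_km_k^2|1-a_k|\ge\delta\langle\eta\rangle^2$ on $T^*\Sigma$.
\end{lem}

\begin{proof}
We have
$|w|^2=\bigl(\sum_{a_k\le1}m_k|\xi_k|\bigr)^2+\bigl(\sum_{a_k>1}m_k|\xi_k|\bigr)^2
\ge\sum_km_k^2|\xi_k|^2$. The last sum is continuous, has no zero by $(J)$, and
grows like $|\eta|^2$.
\end{proof}

We use the semiclassical calculus on $\Sigma$ \cite[Appendix E]{DZ}, with symbol
classes $S^j$ and operator classes $\Psi^j$. Put
$\|f\|_{1,h}=\|f\|_\Sigma+h\|\nabla f\|_\Sigma$. For $B\in\{A,A_D\}$, $u\in\cE_B$
and $\lambda=1/h\ge1$ let
\[
 \cN=\|u\|+h\|(B-\lambda^2)u\|,\qquad f=u|_\Sigma,\qquad
 \varphi_k=h\,\partial_su_k|_\Sigma .
\]
The next lemma concerns a single sheet.

\begin{lem}\label{lem.sheet}
Let $Q=\Op_h(\psi)$ with $\psi\in S^0$ independent of $h$, or let $Q=I$. For small
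$h$ the following holds, with $C$ independent of $u$ and $h$.
\begin{enumerate}
\item[i)] $\bigl|\,\|Q\varphi_k\|_\Sigma^2-((h^2B_k(0)-1)Qf,Qf)_\Sigma\bigr|\le C\cN^2$.
\item[ii)] Suppose $a_k-1\ge\delta\langle\eta\rangle^2$ on $\supp\psi$ for some
$\delta>0$. Then there is $\Lambda_k\in\Psi^1$, with principal symbol $i\xi_k$ on
$\supp\psi$, such that $\|Q(\varphi_k+\Lambda_kf)\|_\Sigma\le C\cN$.
\end{enumerate}
\end{lem}

\begin{proof}
First, $h^2\|\nabla u\|^2=h^2(Bu,u)\le2\cN^2$. Let $v=\chi(s)u_k$, where $\chi=1$
near $0$ and $\supp\chi\subset[0,s_1)$ with $s_1$ small. Write $'$ for
$\partial_s$ and $R(s)=h^2B_k(s)-1$. Then
\[
 h^2v''=Rv+hF,\qquad
 \int_0^{s_1}\bigl(\|F\|_\Sigma^2+\|v\|_{1,h}^2+\|hv'\|_\Sigma^2\bigr)ds\le C\cN^2 .
\]

i) The function $z=Qv$ solves $h^2z''=Rz+hG$ with $G=QF+h^{-1}[Q,R]v$. Since
$[Q,R]\in h\Psi^1$, we have $\int\|G\|_\Sigma^2\,ds\le C\cN^2$. It remains to
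integrate
\[
 \frac d{ds}\bigl(\|hz'\|_\Sigma^2-(Rz,z)_\Sigma\bigr)
 =2\operatorname{Re}(G,hz')_\Sigma-(R'z,z)_\Sigma .
\]

ii) Take $s_1$ so small that $a_k(s,\cdot)-1\ge\frac\delta2\langle\eta\rangle^2$ on
$\supp\psi$ for $s\le s_1$. Let $\beta$ be smooth and positive on $\R$, with
$\beta(x)=\sqrt x$ for $x\ge\delta/2$. Let $\Lambda(s)\in\Psi^1$ be symmetric with
principal symbol $\langle\eta\rangle\beta\bigl((a_k-1)/\langle\eta\rangle^2\bigr)$.
By G\aa rding's inequality, $\Lambda\ge0$ for small $h$. For
$z=Q(hv'+\Lambda v)$ we compute
\[
 hz'-\Lambda z=[Q,\Lambda](hv'+\Lambda v)+Q(R-\Lambda^2)v+hQ(F+\Lambda'v)=:hG .
\]
As $[Q,\Lambda]\in h\Psi^0$ and $Q(R-\Lambda^2)\in h\Psi^1$, again
$\int\|G\|_\Sigma^2\,ds\le C\cN^2$. Now
$\frac d{ds}\|z\|_\Sigma^2\ge-2\|G\|_\Sigma\|z\|_\Sigma$ and $z(s_1)=0$. Hence
$\|z(0)\|_\Sigma^2\le C\cN^2$, and we take $\Lambda_k=\Lambda(0)$.
\end{proof}

We now couple the sheets.

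\begin{theo}\label{th.trace}
Let $B\in\{A,A_D\}$. For all $\lambda\ge1$ and $u\in D(B)$,
\[
 \lambda\|u\|_\Sigma+\sum_k\|\nabla u_k\|_{L^2(\partial\Omega_k)}
 \le C\bigl(\lambda\|u\|+\|(B-\lambda^2)u\|\bigr).
\]
\end{theo}

\begin{proof}
For bounded $\lambda$ this follows from $H^2$ regularity. So let $h$ be small and,
by density, $u\in\cE_B$. Lemma~\ref{lem.sheet}~i) with $Q=I$ gives
\begin{equation}\label{phi}
 \|\varphi_k\|_\Sigma\le C\bigl(\|f\|_{1,h}+\cN\bigr).
\end{equation}
The same computation near $\Gamma_k$, where $u_k=0$, bounds the gradient on
$\Gamma_k$. This settles the case $B=A_D$. For $B=A$ it remains to prove
$\|f\|_{1,h}\le C\cN$.

We drop the index $\Sigma$ in this proof. We write $X\preceq Y$ if
$X\le Y+C\cN+o(1)\|f\|_{1,h}$ as $h\to0$, uniformly in $u$. Here $C$ and $o(1)$ may
depend on the cut-offs.

\emph{Step 1: a fixed point $\rho\in T^*\Sigma$.} Let $\eps\in(0,1)$ satisfy
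$4\eps^2\le|1-a_k(\rho)|$ for all $k$ with $a_k(\rho)\ne1$. Choose
$\psi\in C_c^\infty(T^*\Sigma)$, equal to $1$ near $\rho$, such that
$|a_k-a_k(\rho)|\le\eps^2$ and $|m_k-m_k(\rho)|\le\eps$ on $\supp\psi$. Put
$Q=\Op_h(\psi)$.

Suppose that $P\in\Psi^2$ has a principal symbol $b$ with $|b-b(\rho)|\le\kappa$ on
$\supp\psi$, where $\kappa>0$. Inserting a slightly larger cut-off, we get
\begin{equation}\label{freeze}
 \|PQz-b(\rho)Qz\|\le2\kappa\|Qz\|+o(1)\|z\|,
\end{equation}
and the same for $QP$ in place of $PQ$. There are three kinds of branches.
\begin{itemize}
\item If $a_k(\rho)<1$, then Lemma~\ref{lem.sheet}~i) and \eqref{freeze} give
\[
 \|Q\varphi_k\|^2+\tfrac12(1-a_k(\rho))\|Qf\|^2\le C\cN^2+o(1)\|f\|^2 .
\]
So $\|Q\varphi_k\|\preceq0$ and $\|Qf\|\preceq0$.
\item If $a_k(\rho)=1$, they give $\|Q\varphi_k\|\preceq2\eps\|Qf\|$.
\item If $a_k(\rho)>1$, then $|\xi_k-\xi_k(\rho)|\le\eps$ on $\supp\psi$, and we
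apply Lemma~\ref{lem.sheet}~ii) and \eqref{freeze}.
\end{itemize}
In all three cases
\[
 \|Q\varphi_k+i\xi_k(\rho)Qf\|\preceq2\eps\|Qf\| .
\]
By $(T_1)$ we have $\sum_kQm_k\varphi_k=0$. With \eqref{freeze} and \eqref{phi}
this yields $\|\sum_km_k(\rho)Q\varphi_k\|\preceq2\eps\sum_k\|Q\varphi_k\|$.
Combining the two estimates,
\[
 |w(\rho)|\,\|Qf\|\preceq C_\rho\,\eps\|Qf\|,
\]
with $C_\rho$ independent of $\eps$. Since $w(\rho)\neq0$ by Lemma~\ref{lem.w}, a
small choice of $\eps$ gives $\|Qf\|\preceq0$.

\emph{Step 2: large tangential frequencies.} Take $r$ such that all $a_k\ge2$ for
$|\eta|\ge r$. Let $\psi_\infty$ be smooth, equal to $0$ for $|\eta|\le r$ and to $1$
for $|\eta|\ge2r$, and put $Q_\infty=\Op_h(\psi_\infty)$. Lemma~\ref{lem.sheet}~ii)
applies to every sheet. By $(T_1)$,
$\sum_km_kQ_\infty\varphi_k=\sum_k[m_k,Q_\infty]\varphi_k$, and the commutators are
$O(h)$. Hence $\|Wf\|\preceq0$ for $W=\sum_km_kQ_\infty\Lambda_k$. The principal
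symbol of $W\in\Psi^1$ is $i\psi_\infty w$.

\emph{Step 3: conclusion.} Choose finitely many symbols $\psi_j$ from Step 1 such
that the interiors of the sets $\{\psi_j=1\}$ cover $\{|\eta|\le3r\}$. On
$\{|\eta|>2r\}$ the operator $W$ is elliptic of order one, by Lemma~\ref{lem.w}. A
partition of unity and the elliptic parametrix give
\[
 \|f\|_{1,h}\le C\sum_j\|\Op_h(\psi_j)f\|+C\|Wf\|+Ch\|f\|\le C\cN+o(1)\|f\|_{1,h}.
\]
For small $h$ the last term is absorbed.
\end{proof}

\begin{rem}
The theorem is false without $(J)$. Let all sheets be the upper half of the unit
sphere in $\R^3$, and let $u_k=(x_1+ix_2)^l$. This is an eigenfunction of $A$, and
$\|u\|_\Sigma/\|u\|$ is of order $l^{1/4}$.
\end{rem}

Taking $\lambda=m+1$ in Theorem~\ref{th.trace}, we obtain for $B\in\{A,A_D\}$
\begin{equation}\label{cluster}
 \|\Pi_mu\|_\Sigma\le C\|u\|,\qquad
 \|\nabla(\Pi_mu)_k\|_{L^2(\partial\Omega_k)}\le C(1+m)\|u\| .
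\end{equation}
To pass to the evolution, fix $\theta\in\mathcal S(\R)$ with $|\theta|\ge1$ on
$[0,1]$ and $\supp\widehat\theta\subset[-1,1]$.

\begin{lem}\label{lem.smooth}
Let $B$ be non-negative and self-adjoint with compact resolvent. Let $T$ be a linear
map from $\cE_B$ to a Hilbert space $K$, with $\|T\Pi_m\|\le C(1+m)^\sigma$ for all
$m$. Then $\|Te^{\pm it\sqrt B}v\|_{L^2((0,1);K)}\le C'\|v\|_{\sigma,B}$.
\end{lem}

\begin{proof}
The function $\theta(t)Te^{\pm it\sqrt B}\Pi_mv$ has norm at most
$C(1+m)^\sigma\|\Pi_mv\|$ in $L^2(\R;K)$. Its Fourier transform is supported in
$\pm[m-1,m+2]$. These intervals have bounded overlap, and Plancherel's theorem
gives the claim.
\end{proof}

Together with \eqref{cluster} and Duhamel's formula, this proves the following.

\begin{cor}\label{cor.trace}
Let $I$ be an interval of length at most $1$, let $t_0\in I$, and let
$u_{tt}+Au=F\in L^1(I;H)$ with data in $V\times H$. Then
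\[
 \|u_t\|_{L^2(I\times\Sigma)}+\sum_k\|\nabla u_k\|_{L^2(I\times\partial\Omega_k)}
 \le C\bigl(\|u(t_0)\|_V+\|u_t(t_0)\|+\|F\|_{L^1(I;H)}\bigr).
\]
The traces are defined as the limits of those of $\mathbf 1_{[0,N]}(A)u$ as
$N\to\infty$.
\end{cor}

\section{Comparison with the Dirichlet problems}\label{sec.comp}

\noindent We state the comparison in a form that can be used in both directions.
Mixed norms in this section refer to the time interval $(0,1)$.

\begin{prop}\label{prop.comp}
Let $B\in\{A,A_D\}$. Let $B'$ be non-negative and self-adjoint in $H$ with compact
resolvent, and denote its spectral projections for $\sqrt{B'}\in[m,m+1)$ by
$\Pi'_m$. Suppose that there are a Hilbert space $K$, linear maps $T:\cE_B\to K$
and $T':\cE_{B'}\to K$, and $\sigma\in\{0,1\}$ such that
\begin{gather*}
 (Bu,v)-(u,B'v)=(Tu,T'v)_K\qquad(u\in\cE_B,\ v\in\cE_{B'}),\\
 \|T\Pi_m\|\le C(1+m)^\sigma,\qquad\|T'\Pi'_m\|\le C(1+m)^{1-\sigma}.
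\end{gather*}
If \eqref{range} holds and $B'$ has the property $S(p,q,\gamma)$, then so does $B$.
\end{prop}

\begin{proof}
For $\lambda\ge2$ let $H_\lambda$ be the range of
$\mathbf 1_{[\lambda,2\lambda)}(\sqrt B)$. Consider $u=e^{it\sqrt B}u_0$ with
$u_0\in H_\lambda$ and $\|u_0\|=1$. By Lemma~\ref{lem.smooth},
\begin{equation}\label{Tu}
 \|Tu\|_{L^2K}\le C\lambda^\sigma .
\end{equation}
For every spectral projection $P$ of $B'$ of finite rank, the hypothesis gives
\begin{equation}\label{inter}
 PBu-B'Pu=(T'P)^*Tu .
\end{equation}
Let $P_-,P_0,P_+$ be the spectral projections of $\sqrt{B'}$ for the intervals
$[0,\lambda/2)$, $[\lambda/2,4\lambda)$ and $[4\lambda,\infty)$.

\emph{Step 1: distant frequencies.} Let $M(P)\le1$ be the supremum of
$\|Pu\|_{L^2H}$ over all $u_0$ as above. First let $P$ correspond to
$[4\lambda,L)$ with $L<\infty$. By Cauchy--Schwarz,
\[
 \|T'B'^{-1}P\|^2\le C\sum_{m\ge3\lambda}m^{2(1-\sigma)-4}\le C\lambda^{-1-2\sigma}.
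\]
Moreover $\|B'^{-1}P\|\le(4\lambda)^{-2}$, and $Bu$ is a solution with datum in
$H_\lambda$ of norm at most $4\lambda^2$. Applying $B'^{-1}P$ to \eqref{inter} and
using \eqref{Tu}, we get
\[
 M(P)\le\tfrac14M(P)+C\lambda^{-1/2}.
\]
Letting $L\to\infty$ gives $M(P_+)\le C\lambda^{-1/2}$.

Next apply \eqref{inter} with $P=P_-$ to the solution $B^{-1}u$, whose datum has norm
at most $\lambda^{-2}$. Since $\|B'P_-\|\le\lambda^2/4$ and
$\|T'P_-\|\le C\lambda^{3/2-\sigma}$, we get
$M(P_-)\le\frac14M(P_-)+C\lambda^{-1/2}$. Interpolation with the trivial bound in
$L^\infty H$ yields
\begin{equation}\label{far}
 \|(P_-+P_+)u\|_{L^pL^2}\le C\lambda^{-1/p}.
\end{equation}

\emph{Step 2: comparable frequencies.} By \eqref{inter}, $z=P_0u$ solves
\[
 z_{tt}+B'z=-(T'P_0)^*Tu,\qquad\|z(0)\|\le1,\quad\|z_t(0)\|\le2\lambda .
\]
The data contribute at most $C\lambda^\gamma$ to $\|z\|_{L^pL^q}$. For $g\in L^2K$,
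the dual form of Lemma~\ref{lem.smooth} gives
\[
 \Bigl\|\int_0^1e^{\pm i\tau\sqrt{B'}}(T'P_0)^*g(\tau)\,d\tau\Bigr\|
 \le C\lambda^{1-\sigma}\|g\|_{L^2K}.
\]
Hence, by the property $S(p,q,\gamma)$ of $B'$, the operator
\[
 g\mapsto\int_0^1\frac{\sin((t-\tau)\sqrt{B'})}{\sqrt{B'}}\,(T'P_0)^*g(\tau)\,d\tau
\]
has norm at most $C\lambda^{\gamma-\sigma}$ from $L^2K$ to $L^pL^q$. The
Christ--Kiselev lemma \cite{CK}, \cite[Lemma 3.1]{SmSo00} states that an integral
operator from $L^2_t$ to $L^p_t$, $p>2$, with continuous operator-valued kernel
remains bounded when the integration is restricted to $\tau<t$. The norm grows at
most by a factor depending on $p$. With \eqref{Tu} we obtain
\begin{equation}\label{near}
 \|P_0u\|_{L^pL^q}\le C\lambda^\gamma .
\end{equation}

\emph{Step 3: one dyadic block.} Write $u=e^{-B/\lambda^2}\tilde u$. Then $\tilde u$
is a solution with datum in $H_\lambda$ of norm at most $e^4$. By \eqref{heat},
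\eqref{far}, \eqref{near} and \eqref{range},
\[
 \|u\|_{L^pL^q}\le\|P_0\tilde u\|_{L^pL^q}
 +C\lambda^{\frac d2-\frac dq}\|(P_-+P_+)\tilde u\|_{L^pL^2}\le C\lambda^\gamma .
\]

\emph{Step 4: summation.} Let $v_j\in H_{2^j}$, $j\ge1$, and put
$U_j(t)=\theta(t)e^{it\sqrt B}v_j$. By Step 3 and translation in time,
$\|U_j\|_{L^p(\R;L^q)}\le C2^{j\gamma}\|v_j\|$. The Fourier transform of $U_j$ in $t$
is supported in $[2^{j-1},2^{j+2}]$. We use the Littlewood--Paley inequality in $t$
for $L^q$-valued functions \cite[Chapter 5]{HNVW}, and then Minkowski's inequality,
as $p,q\ge2$:
\[
 \Bigl\|\sum_jU_j\Bigr\|_{L^p(\R;L^q)}^2
 \le C\Bigl\|\Bigl(\sum_j|U_j|^2\Bigr)^{1/2}\Bigr\|_{L^p(\R;L^q)}^2
 \le C\sum_j2^{2j\gamma}\|v_j\|^2 .
\]
The same holds for $e^{-it\sqrt B}$. Finally, the frequencies below $2$ span a
finite-dimensional subspace of $L^q$.
\end{proof}

\begin{theo}\label{th.equiv}
Assume $(J)$ and \eqref{range}. Then $A$ has the property $S(p,q,\gamma)$ if and only
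if $A_D$ has it.
\end{theo}

\begin{proof}
For $u\in\cE_A$ and $v\in\cE_{A_D}$, Green's formula gives
\[
 (Au,v)-(u,A_Dv)=-\Bigl(u,\sum_km_k\partial_sv_k\Bigr)_\Sigma .
\]
By \eqref{cluster}, Proposition~\ref{prop.comp} applies to $(B,B')=(A,A_D)$ with
$\sigma=0$. Taking complex conjugates, it also applies to $(B,B')=(A_D,A)$ with
$\sigma=1$.
\end{proof}

\begin{cor}\label{cor.bss}
Assume $(J)$. Let $2<p<\infty$, $2\le q<\infty$ and $\gamma=\frac d2-\frac dq-\frac1p$.
Then $A$ has the property $S(p,q,\gamma)$ provided that
\[
 \frac3p+\frac{d-1}q\le\frac{d-1}2\quad\text{if }d\le4,\qquad
 \frac1p+\frac1q\le\frac12\quad\text{if }d\ge4 .
\]
\end{cor}

\begin{proof}
By \cite[Theorem 1.1]{BSS}, the Dirichlet Laplace--Beltrami operator of any compact
manifold with boundary has this property. Write $\mu_k=b_k^2\,dv_{\mathrm g_k}$. Then
$B'=(-b_k^{-1}\Delta_{\mathrm g_k}b_k)_k$, with Dirichlet conditions, has it as well.
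The difference $A_D-B'$ is the multiplication by a bounded function. Apply
Proposition~\ref{prop.comp} with $B=A_D$, $K=H$, $T=A_D-B'$, $T'=I$ and $\sigma=0$,
and then Theorem~\ref{th.equiv}.
\end{proof}

\begin{rem}
Counterexamples are transferred too. Let $\Omega_1$ be a ball in a flat torus of
dimension $d\in\{2,3\}$, let $\Omega_2$ be its exterior, and let $c_1\ne c_2$ be
positive constants. Suppose that $\frac2p+\frac{d-1}q=\frac{d-1}2$ and
$4<q<\infty$. By \cite{Iv}, the estimate with
$\gamma=\frac d2-\frac dq-\frac1p$ fails for the Dirichlet problem in the ball. So it
fails for $A$, however small the jump is and whichever medium is faster.
\end{rem}

\section{An a priori estimate for the quintic equation}\label{sec.apriori}

\noindent From now on we consider two media in $\R^3$ as in Section~\ref{sec.data},
we assume $(J')$, and all functions are real. Corollary~\ref{cor.bss} applies to
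$(p,q,\gamma)=(5,10,1)$ and $(4,12,1)$. Hence a solution of $u_{tt}+Au=F$ on an
interval $I\ni t_0$ of length at most $1$ satisfies
\begin{equation}\label{energy.str}
 \|u\|_{L^5L^{10}}+\|u\|_{L^4L^{12}}+\|(u,u_t)\|_{L^\infty(H^1_0\times L^2)}
 \le C\bigl(\|(u,u_t)(t_0)\|_{H^1_0\times L^2}+\|F\|_{L^1L^2}\bigr).
\end{equation}
The usual contraction argument in $L^5L^{10}$ gives, for all data in
$H^1_0\times L^2$, a unique maximal solution of \eqref{nlw} in
\[
 X(I)=C(I;H^1_0)\cap C^1(I;L^2)\cap L^5_{\rm loc}(I;L^{10}).
\]
It depends continuously on the data. It can be continued beyond a finite end point
of $I$ if its $L^5L^{10}$ norm is finite near that point.

We need three identities on a single medium. Let $\nu$ be the outer unit normal of
$\Omega_k$, and put $\partial_cu=c_k\nabla u_k\cdot\nu$ and
\[
 e=\tfrac12u_t^2+\tfrac12c\nabla u\cdot\nabla u+\tfrac16u^6,\qquad\ell=u_t^2-e .
\]

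\begin{lem}\label{lem.id}
Let $u\in X(I)$ solve \eqref{nlw}. Let $\phi(t,x)$ be a Lipschitz function and
$Z(t,x)$ a smooth vector field. Then, in the sense of distributions on $I$,
\begin{align}
 \frac d{dt}\int_{\Omega_k}\phi e
 &=\int_{\Omega_k}\bigl(\phi_te-u_t\,c\nabla u\cdot\nabla\phi\bigr)
   +\int_{\partial\Omega_k}\phi\,u_t\,\partial_cu,\label{id1}\\
 \frac d{dt}\int_{\Omega_k}u_t\,Z\cdot\nabla u
 &=\int_{\Omega_k}\Bigl(u_t\,Z_t\cdot\nabla u-\ell\dive Z
   -\sum_{i,j}(c\nabla u)_i\,\partial_iZ_j\,\partial_ju\Bigr)\label{id2}\\
 &\quad+\frac12\int_{\Omega_k}(Z\cdot\nabla c)\nabla u\cdot\nabla u
   +\int_{\partial\Omega_k}\bigl(\ell\,Z\cdot\nu+\partial_cu\;Z\cdot\nabla u\bigr),\notag\\
 \frac d{dt}\int_{\Omega_k}\phi\,uu_t
 &=\int_{\Omega_k}\phi\bigl(u_t^2-c\nabla u\cdot\nabla u-u^6\bigr)\label{id3}\\
 &\quad+\int_{\Omega_k}u\bigl(\phi_tu_t-c\nabla u\cdot\nabla\phi\bigr)
   +\int_{\partial\Omega_k}\phi\,u\,\partial_cu .\notag
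\end{align}
\end{lem}

\begin{proof}
On a compact subinterval, regard $F=-u^5\in L^1L^2$ as a given source. Multiply the
linear equation for $u^N=\mathbf 1_{[0,N]}(A)u$ by $\phi u^N_t$, by
$Z\cdot\nabla u^N$ or by $\phi u^N$, and integrate by parts. As $N\to\infty$, the
volume terms converge by the energy estimate and the boundary terms by
Corollary~\ref{cor.trace}. It remains to rewrite the terms containing $F$. We have
$u^5\nabla_{t,x}u=\nabla_{t,x}(u^6/6)\in L^1$. So $u^6$ belongs to $W^{1,1}$, with
trace the sixth power of the trace of $u$, and we can integrate by parts in these
terms too.
\end{proof}

Summing \eqref{id1} over $k$ with $\phi=1$ shows that $E=\int_\Omega e$ is conserved.

Corollary~\ref{cor.trace} bounds the traces in terms of $\|u^5\|_{L^1L^2}$, which is
the quantity we want to control. The next bound involves only $E$.

\begin{prop}\label{prop.apriori}
Let $u\in X(I)$ solve \eqref{nlw}, where $|I|\le1$. Then for $k=1,2$
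\[
 \int_I\int_{\partial\Omega_k}\bigl(u_t^2+|\nabla u_k|^2+u^6\bigr)\le C(E+E^3).
\]
\end{prop}

\begin{proof}
We may assume that $I$ is compact, so that all integrals are finite. We integrate
\eqref{id2} over $I$ for fields $Z$ independent of $t$. All terms except the boundary
integral are then $O(E)$.

First let $Z=\nu$ on $\partial\Omega$ and $Z=0$ near $\Sigma$. By the Dirichlet
condition the boundary integrand is $\frac12(c\nu\cdot\nu)|\nabla u|^2$. This gives
the estimate on $\partial\Omega$.

On $\Sigma$ let $\nu$ point out of $\Omega_1$, and put $\zeta_k=\nabla u_k|_\Sigma$.
The coupling conditions say that $\zeta_1-\zeta_2=\alpha\nu$ for a scalar function
$\alpha$, and that $c_1\zeta_1\cdot\nu=c_2\zeta_2\cdot\nu$. Take $Z=0$ near
$\partial\Omega$ and $Z=\pm\nu$ on $\Sigma$, with the sign of $c_2-c_1$, which is
locally constant. Add the identities for $k=1,2$. The terms $u_t^2$ and $u^6$ on
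$\Sigma$ cancel, and the integrand becomes
\[
 \pm\Bigl(\tfrac12c_2\zeta_2\cdot\zeta_2-\tfrac12c_1\zeta_1\cdot\zeta_1
 +\tfrac12(c_1\zeta_1+c_2\zeta_2)\cdot(\zeta_1-\zeta_2)\Bigr)
 =\pm\tfrac12(c_2-c_1)\zeta_1\cdot\zeta_2 .
\]
Suppose that $c_2-c_1$ is positive definite; otherwise exchange the indices. Since
$(c_2-c_1)\zeta_2\cdot\nu=\alpha\,c_1\nu\cdot\nu$, we have
\[
 (c_2-c_1)\zeta_1\cdot\zeta_2=(c_2-c_1)\zeta_2\cdot\zeta_2+\alpha^2\,c_1\nu\cdot\nu
 \ge\delta\bigl(|\zeta_1|^2+|\zeta_2|^2\bigr)
\]
with some $\delta>0$. Therefore
$\int_I\int_\Sigma(|\zeta_1|^2+|\zeta_2|^2)\le CE$.

Let $f=u|_\Sigma$. The trace theorem gives $\|f(t)\|_{L^4(\Sigma)}^2\le CE$. By the
Gagliardo--Nirenberg inequality on the surface $\Sigma$,
\[
 \int_I\|f\|_{L^6(\Sigma)}^6\,dt
 \le C\int_I\|f\|_{L^4(\Sigma)}^4\|f\|_{H^1(\Sigma)}^2\,dt\le CE^3 .
\]
Finally, use \eqref{id2} on $\Omega_1$ alone, with $Z=\nu$ on $\Sigma$ and $Z=0$ near
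$\partial\Omega$. It expresses $\frac12\int_I\int_\Sigma u_t^2$ through quantities that
are already bounded.
\end{proof}

\section{Non-concentration and global existence}\label{sec.global}

\noindent The equation is invariant under translation and reversal of time. So we
consider a solution $u\in X((0,t_0])$ with $t_0\le1$, and study it as $t\to0^+$.
Constants may now depend on $E$. By Proposition~\ref{prop.apriori},
\[
 \omega(t):=\sum_k\int_0^t\int_{\partial\Omega_k}
 \bigl(u_t^2+|\nabla u_k|^2+u^6\bigr)\longrightarrow0\qquad(t\to0).
\]
Thus the exchange of energy between the media becomes negligible, and we can treat
them separately.

\begin{prop}\label{prop.noconc}
For $k=1,2$ and $x_0\in\overline{\Omega_k}$,
\[
 \lim_{\eps\to0}\ \limsup_{t\to0}\int_{\Omega_k\cap B(x_0,\eps)}u(t,x)^6\,dx=0 .
\]
\end{prop}

\begin{proof}
After an affine change of variables, $x_0=0$ and $c_k(0)$ is the identity matrix.
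Volume integrals are taken over $\Omega_k$.

\emph{Step 1: the energy outside the light cone of $\Omega_k$.} Choose $\kappa>0$ with
$\|c_k(x)\|^{1/2}\le1+\kappa|x|$, and put $\rho(x)=\kappa^{-1}\log(1+\kappa|x|)$. Then
$c\nabla\rho\cdot\nabla\rho\le1$. For $\eps\ge0$ let
\[
 E_\eps(t)=\int_{\{\rho<t+\eps\}}e(t).
\]
Apply \eqref{id1} to $\phi=\beta(t+\eps-\rho)$, where $\beta$ is smooth and
non-decreasing with values in $[0,1]$. The volume integrand is
$\beta'\,(e+u_t\,c\nabla u\cdot\nabla\rho)\ge0$. Letting $\beta$ tend to the Heaviside
function, we find
\[
 E_\eps(\tau)\le E_\eps(t)+C\omega(t)\qquad(0<\tau<t).
\]
For $\eps=0$ this shows that $E_*=\lim_{t\to0}E_0(t)$ exists. Letting first
$\tau\to0$, then $\eps\to0$ and then $t\to0$, we get
$\lim_{\eps\to0}\limsup_{\tau\to0}E_\eps(\tau)\le E_*$. Consequently
\begin{equation}\label{shell}
 \lim_{\eps\to0}\ \limsup_{t\to0}\int_{\{t\le\rho<t+\eps\}}e(t)=0 .
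\end{equation}
Let $D_t=\{x\in\Omega_k:\rho(x)\ge t,\ |x|\le3t\}$. By \eqref{shell} and H\"older's
inequality,
\begin{equation}\label{shell2}
 \int_{D_t}\bigl(e+t^{-2}u^2\bigr)\longrightarrow0\qquad(t\to0).
\end{equation}
Let $\chi(t,x)=\chi_0(x/t)$, where $\chi_0$ is smooth, $0\le\chi_0\le1$, $\chi_0=1$ on
$B(0,2)$ and $\supp\chi_0\subset B(0,3)$. For small $t$ the first derivatives of $\chi$
are $O(1/t)$ and vanish in $\Omega_k\setminus D_t$. Moreover $\int\chi e\to E_*$.

\emph{Step 2: the dilation identity.} Put
\[
 M(t)=\int\chi\,u_t\,(x\cdot\nabla u+u),
\]
so that $|M(t)|\le Ct$. Add \eqref{id2} with $Z=\chi x$ and \eqref{id3} with
$\phi=\chi$. The terms with derivatives of $\chi$ tend to zero by \eqref{shell2}, and
the term with $x\cdot\nabla c$ is $O(t)$. Hence
\[
 M'(t)=-\int\chi\bigl(e+\tfrac13u^6\bigr)+o(1)+b(t),
\]
where
\[
 |b(t)|\le C\int_{\partial\Omega_k\cap B(0,3t)}
 \Bigl(t\,(u_t^2+|\nabla u|^2+u^6)+|u|\,|\nabla u|\Bigr).
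\]
The set $(0,t)\times(\partial\Omega_k\cap B(0,3t))$ has measure $O(t^3)$. So the
integral of $u^2$ over it is at most $Ct^2\omega(t)^{1/3}$, and
$\int_0^t|b|\le Ct\,(\omega(t)+\omega(t)^{2/3})=o(t)$. Integrating from $0$ to $t$, we
obtain
\begin{equation}\label{lower}
 -M(t)\ge tE_*-o(t).
\end{equation}

\emph{Step 3: an upper bound at fixed time.} An integration by parts gives
\[
 \int\chi(x\cdot\nabla u+u)^2=\int\chi\bigl((x\cdot\nabla u)^2-2u^2\bigr)
 -\int(x\cdot\nabla\chi)u^2+\int_{\partial\Omega_k}\chi\,(x\cdot\nu)\,u^2 .
\]
The second term on the right is $o(t^2)$ by \eqref{shell2}. The third vanishes for
small $t$ unless $0\in\partial\Omega_k$. In that case $|x\cdot\nu|\le C|x|^2$, so the
term is at most $Ct^3\|u(t)\|_{L^4(\partial\Omega_k)}^2\le Ct^3$. On $\{\rho<t\}$ we
have $|x|\le t+O(t^2)$, and on the support of $\chi$ the matrix $c$ is the identity up
to $O(t)$. Using \eqref{shell2} once more,
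\[
 \int\chi(x\cdot\nabla u+u)^2\le t^2\int\chi\,c\nabla u\cdot\nabla u+o(t^2).
\]
Therefore
\[
 |M(t)|\le\frac t2\int\chi u_t^2+\frac1{2t}\int\chi(x\cdot\nabla u+u)^2
 \le tE_*-\frac t6\int\chi u^6+o(t).
\]
Comparison with \eqref{lower} shows that $\int\chi u^6\to0$. Together with
\eqref{shell} this proves the assertion.
\end{proof}

To localize \eqref{energy.str} we need cut-off functions that preserve $(T_1)$.

\begin{lem}\label{lem.cut}
There are constants $L\ge2$ and $C$ with the following property. For all small
$\eps>0$ and all $x\in\overline\Omega$ there is $\psi\in C_c^\infty(B(x,L\eps))$ such
that $0\le\psi\le1$, $\psi=1$ on $B(x,\eps)$, $|\nabla\psi|\le C/\eps$ and
$\|\dive(c\nabla\psi)\|_{L^\infty(\Omega)}\le C/\eps^2$, the divergence being taken in
the sense of distributions on $\Omega$.
\end{lem}

\begin{proof}
If $\operatorname{dist}(x,\Sigma)\ge2\eps$, take a radial function supported in
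$B(x,2\eps)$. Otherwise pick $y_0\in\Sigma$ with $|x-y_0|<2\eps$. By $(J')$ the field
$Y=(c_2-c_1)\nu$ is transversal to $\Sigma$. So $(s,y)\mapsto y+sY(y)$ defines
coordinates near $\Sigma$. Put
\[
 \psi=\beta\Bigl(\frac s{L'\eps}\Bigr)\,\beta\Bigl(\frac{|y-y_0|}{L'\eps}\Bigr),
\]
where $\beta\in C_c^\infty((-2,2))$, $0\le\beta\le1$, $\beta=1$ on $[-1,1]$, and $L'$ is
a large constant. Then $Y\cdot\nabla\psi=0$ on $\Sigma$. Thus $c\nabla\psi\cdot\nu$ has
no jump, and $\dive(c\nabla\psi)$ contains no surface measure. The other properties
are clear.
\end{proof}

\begin{theo}\label{th.global}
Let $\Omega\subset\R^3$, $\Sigma$ and $c$ describe two media as in
Section~\ref{sec.data}, and assume $(J')$. For all real data
$(u(0),u_t(0))\in H^1_0(\Omega)\times L^2(\Omega)$, equation \eqref{nlw} has a unique
solution in
\[
 C(\R;H^1_0(\Omega))\cap C^1(\R;L^2(\Omega))\cap L^5_{\rm loc}(\R;L^{10}(\Omega)).
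\]
Its energy is conserved, and on bounded time intervals it depends continuously on the
data.
\end{theo}

\begin{proof}
We have $\|u\|_{L^{10}}^5\le\|u\|_{L^6}\|u\|_{L^{12}}^4$. By the continuation criterion
it is therefore enough to show that a solution $u\in X((0,t_0])$ belongs to
$L^4((0,t_1);L^{12})$ for some $t_1>0$.

Let $\delta>0$. By Proposition~\ref{prop.noconc} and the compactness of
$\overline\Omega$, there are a small $\eps>0$ and $t_1\in(0,\eps^2]$ with
\[
 \|u(t)\|_{L^6(\Omega\cap B(x,L\eps))}\le\delta
 \qquad(x\in\overline\Omega,\ 0<t\le t_1).
\]
For $0<\tau\le t_1$ put
\[
 \Phi(\tau)=\sup_{x\in\overline\Omega}
 \|u\|_{L^4((\tau,t_1);L^{12}(\Omega\cap B(x,\eps)))} .
\]
By \eqref{energy.str} we have $u\in L^4_{\rm loc}L^{12}$. So $\Phi$ is finite and
continuous, and $\Phi(t_1)=0$. With $\psi$ from Lemma~\ref{lem.cut},
\[
 (\partial_t^2+A)(\psi u)=-\psi u^5-2c\nabla\psi\cdot\nabla u-u\dive(c\nabla\psi).
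\]
The data of $\psi u$ at $t_1$ are bounded in $H^1_0\times L^2$ independently of $\eps$,
because $\|u\nabla\psi\|_{L^2}\le\|\nabla\psi\|_{L^3}\|u\|_{L^6}\le C$. The last two
source terms have $L^1L^2$ norm at most $Ct_1\eps^{-2}\le C$. The set
$\Omega\cap B(x,L\eps)$ is covered by balls of radius $\eps$ centred in
$\overline\Omega$, whose number depends only on $L$. Hence
$\|\psi u^5\|_{L^1((\tau,t_1);L^2)}\le C\delta\,\Phi(\tau)^4$. Now \eqref{energy.str}
gives
\[
 \Phi(\tau)\le C_1+C_1\delta\,\Phi(\tau)^4 ,
\]
with $C_1$ independent of $\delta$, $\eps$, $t_1$ and $\tau$. Choose
$\delta<(2C_1)^{-4}$. Then $\Phi$ never takes the value $2C_1$, so $\Phi<2C_1$ on
$(0,t_1]$. Covering $\Omega$ by finitely many balls of radius $\eps$ completes the
proof.
\end{proof}

\begin{rem}
Estimate \eqref{energy.str}, and with it the local theory for the quintic equation,
holds for every three-dimensional configuration satisfying $(J)$. This includes
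$n\ge3$ sheets and jumps of the density. We have not proved global existence for large
data in that generality, because Proposition~\ref{prop.apriori} uses the form of
\eqref{nlw} and $(J')$. Jumps that vanish at some points of $\Sigma$ are not covered by
our results.
\end{rem}

\end{document}
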